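\documentclass{amsart}
\usepackage{amssymb,enumerate}

\newcommand{\HH}{\mathbb{H}^{n+1}}
\newcommand{\Sn}{\mathbb{S}^{n}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ho}{\mathring{h}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\begin{document}

\title[Ancient solutions in hyperbolic spaces]{Ancient Solutions of Mean Curvature Flow in Hyperbolic Spaces and Metrics of Nonnegative Scalar Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the ancient solutions of mean curvature flow in $\HH$, $n\ge2$, whose mean curvature is at least that of a horosphere. No convexity, pinching or compactness is assumed. We first prove that these solutions, continued through singularities by the level set flow, correspond bijectively to the possibly singular conformal metrics of nonnegative scalar curvature on the sphere at infinity. We then show that the smooth compact ones automatically satisfy a quadratic pinching inequality. In $\mathbb{H}^3$ all the solutions are smooth and convex, and the compact ones correspond to the closed convex surfaces in $\mathbb{R}^3$.
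\end{abstract}

\maketitle

\section{Introduction}

A smooth family of immersions $F:M^n\times(T_1,T_2)\to N$ into a Riemannian manifold moves by mean curvature flow if
\begin{equation}
\frac{\partial F}{\partial t}=\vec H,
\end{equation}
where $\vec H$ is the mean curvature vector of $M_t=F(M,t)$. The solution is called ancient when $T_1=-\infty$. We always assume $n\ge2$. We write $H=|\vec H|$, and we denote the second fundamental form by $h$ and its tracefree part by $\ho$.

Huisken \cite{H84} proved that closed convex hypersurfaces in Euclidean space contract to round points. Convergence theorems in hyperbolic space were obtained by Huisken \cite{H86} and Andrews--Chen \cite{AC} for hypersurfaces, and by Liu--Xu--Ye--Zhao \cite{LXYZ} and Lei--Xu \cite{LX} in higher codimension. The hypotheses of all these theorems imply that $H$ exceeds $n$, the mean curvature of a horosphere. The inequality $H\ge n$ is preserved by the flow of closed hypersurfaces, and it holds whenever $M_t$ has nonnegative scalar curvature.

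Ancient solutions have been studied mostly under convexity or pinching assumptions. Daskalopoulos--Hamilton--Sesum \cite{DHS} classified the closed convex ones in the plane. In higher dimensions, Wang \cite{W} studied convex solutions through their arrival times, and Huisken--Sinestrari \cite{HS} characterized the shrinking spheres in Euclidean space and in the sphere. Following work of Brendle--Choi \cite{BC}, Angenent--Daskalopoulos--Sesum \cite{ADS} and others, Bamler--Lai \cite{BL} classified the asymptotically cylindrical solutions in Euclidean space. Solutions in slabs were studied by Bourni--Langford--Tinaglia \cite{BLT1,BLT2}. Much less is known in hyperbolic space. Lei--Xu--Zhao \cite{LXZ} proved that a compact ancient solution of any codimension is a family of shrinking spheres if $H>n$ and
\begin{equation}\label{eq:LXZ}
|\ho|^2\le kH^2\Big(1-\frac{n^2}{H^2}\Big)^{2+\varepsilon}
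\end{equation}
for some $\varepsilon>0$ and an explicit constant $k$.

In this paper we remove the pinching condition for hypersurfaces and determine all ancient solutions in $\HH$ with $H\ge n$. We call a solution \emph{compact} if $M$ is closed and connected. We call it \emph{properly embedded} if $M_t$ is the nonempty boundary of a closed domain $\Omega_t$ which depends smoothly on $t$, with $\vec H$ pointing into $\Omega_t$. In the latter case, the function $u$ which equals $-nt$ on $M_t$ satisfies
\begin{equation}\label{eq:main}
\cF[u]:=|Du|\operatorname{div}\frac{Du}{|Du|}=n,
\end{equation}
and $H=n/|Du|$. We therefore define a \emph{weak ancient solution with $H\ge n$} to be a $1$-Lipschitz viscosity solution $u:\HH\to\mathbb{R}$ of \eqref{eq:main}. The set of these functions is denoted by $\cA$. The sets $\Omega_t=\{u\le-nt\}$ move by the level set flow of \cite{CGG,ES,I}.

Let $(r,\xi)\in[0,\infty)\times\Sn$ be polar coordinates about a point $o$, and let $g_0$ be the round metric on $\Sn$. Since $u$ is $1$-Lipschitz, the monotone limit
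\begin{equation}\label{eq:trace}
f_u(\xi)=\lim_{r\to\infty}\big(r-u(r,\xi)\big)\in(-\infty,+\infty]
\end{equation}
exists. We call $e^{2f_u}g_0$ the \emph{metric at infinity}. It does not depend on $o$. For smooth $\varphi$, the scalar curvature of $e^{2\varphi}g_0$ is $(n-1)e^{-2\varphi}\cR[\varphi]$, where
\[
\cR[\varphi]=n-2\Delta\varphi-(n-2)|\nabla\varphi|^2 .
\]
Let $\cC$ be the set of lower semicontinuous functions $f:\Sn\to(-\infty,+\infty]$, $f\not\equiv+\infty$, for which $e^{2f}g_0$ has nonnegative scalar curvature in the viscosity sense. This means that $\cR[\varphi]\ge0$ at any point where a smooth function $\varphi$ touches $f$ from below. Our main result is the following.

\begin{theorem}\label{thm:main}
The map $u\mapsto f_u$ is a bijection from $\cA$ onto $\cC$, and $u\le v$ if and only if $f_u\ge f_v$. If a smooth ancient solution in $\HH$ with $H\ge n$ is compact or properly embedded, then $M_t=\{u=-nt\}$ for exactly one $u\in\cA$.
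\end{theorem}

The round metric gives the shrinking spheres, and the flat metric gives the horospheres. The product metric of $\mathbb{H}^j\times\mathbb{S}^{n-j}$, $j\le n/2$, gives the shrinking tubes about $\mathbb{H}^j$. Translating a solution in time rescales its metric at infinity. By uniqueness, a solution is invariant under every M\"obius transformation which preserves that metric.

The set $\cC$ is explicit. Put $\gamma=\frac{n-2}{2}$. The condition $f\in\cC$ says that $e^{\gamma f}$ is superharmonic for the conformal Laplacian if $n\ge3$, and that $\Delta f\le1$ if $n=2$. By the Riesz representation theorem, $\cC$ consists exactly of the functions
\begin{equation}\label{eq:riesz}
f(\xi)=\begin{cases}
\dfrac1\gamma\log\displaystyle\int_{\Sn}|\xi-\zeta|^{-2\gamma}\,d\mu(\zeta), & n\ge3,\\[3mm]
b-\displaystyle\int_{\mathbb{S}^2}\log|\xi-\zeta|^2\,d\mu(\zeta), & n=2.
\end{cases}
\end{equation}
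For $n\ge3$, $\mu$ is an arbitrary nonzero finite positive Borel measure. For $n=2$, $\mu$ is a probability measure and $b\in\mathbb{R}$. These data are determined by $f$. Up to a universal error, the solution can be recovered from them by a Poisson integral. Let $P$ be the Poisson kernel \eqref{eq:P} below, and set
\[
\Pi(x)=\begin{cases}
-\frac1\gamma\log\int P(x,\zeta)^\gamma\,d\mu(\zeta), & n\ge3,\\[1mm]
-b-\int\log P(x,\zeta)\,d\mu(\zeta), & n=2.
\end{cases}
\]

\begin{theorem}\label{thm:poisson}
Let $u\in\cA$, with $f_u$ given by \eqref{eq:riesz}. Then $\Pi\le u\le\Pi+\log8$. All the sets $\Omega_t$ are compact if and only if
\begin{enumerate}[\upshape(i)]
\item $\sup_\xi\mu(B(\xi,\sigma))=o(\sigma^{\gamma})$ as $\sigma\to0$, for $n\ge3$;
\item every atom of $\mu$ has mass less than $\frac12$, for $n=2$.
\end{enumerate}
\end{theorem}

Although we assume no pinching, a pinching inequality holds automatically.

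\begin{theorem}\label{thm:pinch}
Every smooth compact ancient solution in $\HH$ with $H\ge n$ satisfies
\begin{equation}\label{eq:pinch}
|\ho|^2\le\frac1nH^2\Big(1-\frac{n^2}{H^2}\Big).
\end{equation}
Consequently, a smooth compact ancient solution has $H\ge n$ at all times if and only if it has nonnegative scalar curvature at all times.
\end{theorem}

For even $n$, the tubes about $\mathbb{H}^{n/2}$ satisfy \eqref{eq:pinch} with equality. We also show in Section 4 that the theorem of Lei--Xu--Zhao fails for $\varepsilon=0$, however small $k>0$ is.

For $n\ge3$ the solutions in Theorem \ref{thm:main} can become singular before they disappear, and we do not determine which measures give smooth flows. For surfaces this issue does not arise.

\begin{theorem}\label{thm:surface}
Let $n=2$ and $u\in\cA$. The level sets $M_t=\{u=-2t\}$, $t<-\frac12\inf u$, form a smooth convex solution with nonnegative intrinsic curvature. The congruence classes of maximal compact ancient solutions in $\mathbb{H}^3$ with $H\ge2$ correspond bijectively to the congruence classes of closed convex surfaces in $\mathbb{R}^3$, doubly covered planar convex domains included. The convex surface is isometric to the metric at infinity.
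\end{theorem}

The classification also passes to quotients.

\begin{theorem}\label{thm:klein}
Let $n\ge3$, and let $\Gamma$ be a nonelementary torsion-free discrete group of isometries of $\HH$ with critical exponent $\delta(\Gamma)$. Then $\HH/\Gamma$ carries a weak ancient solution with $H\ge n$ if and only if $\delta(\Gamma)\le\frac{n-2}{2}$. If equality holds and $\Gamma$ is convex cocompact, the solution is unique up to translation in time.
\end{theorem}

The relation between hypersurfaces in $\HH$ and conformal metrics on $\Sn$ goes back to Epstein \cite{E}; see also \cite{EGM,MP}. Non-round limits at infinity are known for the inverse mean curvature flow \cite{HW}. The main difficulty in Theorem \ref{thm:main} is uniqueness. A function in $\cC$ may be infinite on a dense set, so the limit \eqref{eq:trace} need not be uniform. Moreover, the flows may be singular, so the classical strong maximum principle does not apply. We use instead the fact that the condition $H\ge n$ keeps the distance between two nested flows from decreasing, despite the negative curvature of $\HH$. We localize this fact with a weight which discards the exceptional part of the sphere at infinity. The localization adapts Caffarelli's sup-convolutions over balls of variable radius \cite{C} and Ilmanen's localized avoidance principle (see \cite{CCMS}).

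Section 2 contains the tools on viscosity solutions and potentials. Theorem \ref{thm:main} is proved in Section 3, and Theorems \ref{thm:poisson}--\ref{thm:klein} are proved in Section 4.

\section{Preliminaries}

We denote by $d$ and $D$ the distance and the connection of $\HH$. The Poisson kernel is
\begin{equation}\label{eq:P}
P((r,\xi),\zeta)=\frac{e^r}{1+|\xi-\zeta|^2/\sigma(r)^2},\qquad \sigma(r)=\frac{2}{\sqrt{e^{2r}-1}} .
\end{equation}
We have $r-d(x,(r,\zeta))\to\log P(x,\zeta)$ as $r\to\infty$, uniformly in $\zeta$. The Busemann function $B=-\log P(\cdot,\zeta)$ satisfies
\begin{equation}\label{eq:busemann}
|DB|=1,\qquad D^2B=\langle\cdot,\cdot\rangle-dB\otimes dB .
\end{equation}
If the origin is moved to $x$, then $g_0$ becomes $P(x,\cdot)^2g_0$ and $f_u$ becomes $f_u-\log P(x,\cdot)$. This is why the metric at infinity does not depend on the origin.

We write $\tr_V$ for the trace over a tangent hyperplane $V$. Thus $\cF[\phi]=\tr_VD^2\phi$ with $V=(D\phi)^\perp$. An upper semicontinuous function $u$ is a \emph{subsolution} if, at any point where a smooth $\phi$ touches $u$ from above, $\tr_VD^2\phi\ge n$ for some hyperplane $V$ orthogonal to $D\phi$. A lower semicontinuous function $v$ is a \emph{supersolution} if $\cF[\phi]\le n$ at any point where a smooth $\phi$ touches $v$ from below and $D\phi\ne0$. A viscosity solution is both. This is equivalent to the usual definition, cf.\ \cite{BG}. Both properties pass to locally uniform limits.

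For increasing $\theta$ we have $\cF[\theta(\phi)]=\theta'(\phi)\cF[\phi]$. Approximating $\max\{\cdot,c\}$ by smooth $\theta$ with $0<\theta'\le1$, we see that $\max\{v,c\}$ is a supersolution whenever $v$ is. The shrinking spheres about $y$ are given by the smooth solution $\log\cosh d(\cdot,y)$.

We recall the comparison principle and its standard proof.

\begin{lemma}\label{lem:comp}
Let $G\subset\HH$ be bounded and open. Let $u$ and $-v$ be bounded and upper semicontinuous on $\overline G$, with $u$ a subsolution and $v$ a supersolution in $G$. If $u\le v$ on $\partial G$, then $u\le v$ in $G$.
\end{lemma}

\begin{proof}
In the half-space model with height $z$ and Euclidean derivatives $\partial$, we have $\cF[\phi]=z^2\tr_V\partial^2\phi-nz\,\partial_z\phi$. Suppose $\max(u-v)>0$. For small $\delta>0$ and large $k$, the function $(1+\delta)u(x)-v(y)-k|x-y|^4$ attains its maximum at a point $(x,y)\in G\times G$, and $k|x-y|^4\to0$ as $k\to\infty$. We have $x\ne y$, because a function with vanishing gradient and Hessian cannot touch $u$ from above. Let $p=4k|x-y|^2(x-y)$. The theorem on sums \cite{CIL} gives matrices $X\le Y$ with
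\[
\frac{(1+\delta)n}{z(x)^2}+\frac{np_z}{z(x)}\le\tr_{p^\perp}X\le\tr_{p^\perp}Y\le\frac{n}{z(y)^2}+\frac{np_z}{z(y)} .
\]
Since $|p|\,|x-y|\to0$, this is impossible for large $k$.
\end{proof}

The next lemma moves a test function from one point to another.

\begin{lemma}\label{lem:transfer}
Let $N$ be the unit tangent of the geodesic from $y_0$ to $x_0\ne y_0$, and identify the tangent spaces along it by parallel transport. Let $\rho$ be smooth near $y_0$, with $\rho(y_0)=d(x_0,y_0)$ and $|D\rho|<1$. Let $\phi$ be smooth near $x_0$, with $D\phi(x_0)=qN$ and $q>0$. Then there is a smooth map $\Phi$ near $y_0$, with $\Phi(y_0)=x_0$ and $d(\Phi(y),y)=\rho(y)$, such that $\psi=\phi\circ\Phi$ satisfies $D\psi=q(N+D\rho)$ and
\begin{equation}\label{eq:transfer}
\begin{split}
\cF[\psi]\ge{}& e^{2\rho}\cF[\phi](x_0)-qn(e^{2\rho}-1)\\
&+q\big(\tr_VD^2\rho-2|D\rho|^2-|D\rho|^4\coth\rho\big)
\end{split}
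\end{equation}
at $y_0$, where $V=(N+D\rho)^\perp$.
\end{lemma}

\begin{proof}
Let $\alpha$ be the angle between $N$ and $N+D\rho$. It is acute, and
\[
1-\cos\alpha\le\sin^2\alpha\le|D\rho|^2 .
\]
Choose orthonormal bases $\{a_i\}$ of $N^\perp$ and $\{e_i\}$ of $V$ with $e_i=a_i$ for $i<n$ and $e_n=\cos\alpha\,a_n-\sin\alpha\,N$. Put $\lambda=e^{\rho(y_0)}$.

The differential of $d$ at $(x_0,y_0)$ is $(a,e)\mapsto\langle N,a-e\rangle$. So the vectors $(\lambda a_i,e_i)$ are tangent to the hypersurface $\{d(x,y)=\rho(y)\}$, whose projection to the $y$ variable is a submersion. Choose a local section $y\mapsto(\Phi(y),y)$ with $d\Phi(e_i)=\lambda a_i$ at $y_0$. Differentiating $d(\Phi(y),y)=\rho(y)$ once gives the formula for $D\psi$. Differentiating it twice along the geodesic with velocity $e_i$ gives
\[
D^2\psi(e_i,e_i)=\lambda^2D^2\phi(a_i,a_i)+q\big(D^2\rho(e_i,e_i)-I_i\big),
\]
where $I_i$ is the Hessian of $d$ in the direction $(\lambda a_i,e_i)$. By the second variation formula,
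\[
I_i=\big(\lambda^2+1-\langle e_i,N\rangle^2\big)\coth\rho-\frac{2\lambda\langle a_i,e_i\rangle}{\sinh\rho} .
\]
Using $\lambda=\cosh\rho+\sinh\rho$, we obtain
\[
\sum_iI_i=n(\lambda^2-1)+2(1-\cos\alpha)+(1-\cos\alpha)^2\coth\rho .
\]
This proves \eqref{eq:transfer}.
\end{proof}

We deduce two ways of producing supersolutions. The first will be used for existence and the second for uniqueness.

\begin{lemma}\label{lem:super}
Let $v$ be a continuous supersolution on $\HH$.
\begin{enumerate}[\upshape(i)]
\item If $v$ is bounded below, then $\hat v(x)=\min_y\,(v(y)+d(x,y))$ is a supersolution.
\item Suppose that $v$ is $1$-Lipschitz. Let $\Theta\ge0$ be a smooth function such that
\begin{equation}\label{eq:Theta}
|D\Theta|\le n\Theta,\qquad \tr_VD^2\Theta\le-\tfrac12|D\Theta|\quad\text{for all hyperplanes }V .
\end{equation}
There is $\varepsilon_0(n)\in(0,1)$ such that, for $0<\varepsilon\le\varepsilon_0$ and $\rho=\varepsilon(1-\Theta)_+^2$, the function
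\[
v_\rho(x)=\min\{v(y):d(x,y)\le\rho(y)\}
\]
is a supersolution.
\end{enumerate}
\end{lemma}

\begin{proof}
Both functions are lower semicontinuous and at most $v$. Let $\phi$ touch one of them from below at $x_0$, with $D\phi(x_0)\ne0$, and let the minimum at $x_0$ be attained at $y_0$. If $y_0=x_0$, then $\phi$ touches $v$ from below, and we are done. So assume $y_0\ne x_0$.

(i) We have $\phi\le v(y_0)+d(\cdot,y_0)$ near $x_0$, with equality at $x_0$. Hence $D\phi(x_0)=N$. Apply Lemma \ref{lem:transfer} with the constant $\rho=d(x_0,y_0)$. Then $\psi-\rho$ touches $v$ from below at $y_0$, so
\[
n\ge\cF[\psi]\ge e^{2\rho}\cF[\phi]-n(e^{2\rho}-1).
\]
Thus $\cF[\phi]\le n$.

(ii) Near $x_0$ we have $\phi\le v(y_0)=\phi(x_0)$ on the closed ball of radius $\rho(y_0)$ about $y_0$. Hence $d(x_0,y_0)=\rho(y_0)$ and $D\phi(x_0)=qN$ with $q>0$. On $\{\rho>0\}$, condition \eqref{eq:Theta} gives
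\[
\tr_VD^2\rho\ge\tfrac12|D\rho|,\qquad |D\rho|\le2n\sqrt{\varepsilon\rho}\le2n\varepsilon .
\]
We choose $\varepsilon_0$ so small that these bounds imply
\[
n(e^{2\rho}-1)+2|D\rho|+|D\rho|^3\coth\rho\le\tfrac12 .
\]
The function $\psi$ of Lemma \ref{lem:transfer} satisfies $\psi(y)\le v_\rho(\Phi(y))\le v(y)$, with equality at $y_0$. Therefore $\cF[\psi]\le n$ at $y_0$. Since $v$ is $1$-Lipschitz, we also have $q(1-|D\rho|)\le|D\psi|\le1$ there. Now \eqref{eq:transfer} yields
\[
n\ge e^{2\rho}\cF[\phi]-q(1-|D\rho|)\,n(e^{2\rho}-1)\ge e^{2\rho}\cF[\phi]-n(e^{2\rho}-1).
\]
Again $\cF[\phi]\le n$.
\end{proof}

For a function $f$ on $\Sn$ which is bounded below, we set
\[
E_f(x)=\sup_{\zeta\in\Sn}\big(\log P(x,\zeta)-f(\zeta)\big).
\]
The level sets of $E_f$ are envelopes of horospheres, as in \cite{E}. For $f\in\cC$ and $\sigma>0$, we define $f_\sigma$ by replacing $|\xi-\zeta|^2$ with $|\xi-\zeta|^2+\sigma^2$ in \eqref{eq:riesz}.

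\begin{lemma}\label{lem:pot}
Let $f\in\cC$. Then
\begin{enumerate}[\upshape(i)]
\item $f_\sigma$ is smooth, $\cR[f_\sigma]>0$, and $f_\sigma\uparrow f$ as $\sigma\downarrow0$;
\item $\int_{\Sn}(f-f_\sigma)\le C(n)\,\sigma^2\log(1/\sigma)$ for $\sigma\le\frac12$;
\item $r-f(\xi)\le E_f(r,\xi)\le r-f_{\sigma(r)}(\xi)$ for $r>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:P}, the metric $(|\cdot-\zeta|^2+\sigma^2)^{-2}g_0$ is round for each $\zeta$. The condition $\cR[\varphi]>0$ is linear in $e^{\gamma\varphi}$ for $n\ge3$ and affine in $\varphi$ for $n=2$, so it survives integration against $\mu$. Together with monotone convergence, this gives (i).

For (ii) we may assume that $\mu$ has mass one. Write $a=|\xi-\zeta|$. If $n\ge3$, then $f_\sigma\ge-\log5$, and hence
\[
f-f_\sigma\le C(e^{\gamma f}-e^{\gamma f_\sigma})\le C\int a^{2-n}\min\{1,\sigma^2/a^2\}\,d\mu(\zeta).
\]
If $n=2$, then $f-f_\sigma=\int\log(1+\sigma^2/a^2)\,d\mu(\zeta)$. In both cases (ii) follows by integrating in $\xi$.

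The first inequality in (iii) follows by taking $\zeta=\xi$ in the definition of $E_f$. The triangle and Cauchy--Schwarz inequalities give
\[
|\xi'-\zeta|^2\le\big(|\xi-\zeta|^2+\sigma^2\big)\big(1+|\xi-\xi'|^2/\sigma^2\big).
\]
Thus $f(\xi')+\log(1+|\xi-\xi'|^2/\sigma^2)\ge f_\sigma(\xi)$ for all $\xi'$. By \eqref{eq:P}, this is the second inequality.
\end{proof}

\section{Classification of ancient solutions in hyperbolic spaces}

A smooth solution is given only up to some time, so we also work with truncated solutions. For $c\in[-\infty,\infty)$, let $\cA_c$ be the set of $1$-Lipschitz supersolutions $u$ on $\HH$ such that $u\ge c$, $u\not\equiv c$, and $u$ is a subsolution on $\{u>c\}$. Thus $\cA_{-\infty}=\cA$. We define $f_u$ by \eqref{eq:trace}. It is lower semicontinuous and at least $-u(o)$. By applying Lemma \ref{lem:comp} on $G\cap\{u>c\}$, we may compare $u\in\cA_c$ with any supersolution which is at least $c$.

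\subsection{The metric at infinity}

We begin with smooth data.

\begin{lemma}\label{lem:smooth}
For every $\varphi\in C^\infty(\Sn)$ there is a smooth solution $w$ of \eqref{eq:main} without critical points, defined outside a compact set, such that
\begin{equation}\label{eq:wexp}
w(r,\xi)=r-\varphi+\frac{e^{-2r}}{n}\big(n+2|\nabla\varphi|^2-2\Delta\varphi\big)+O(e^{-4r}).
\end{equation}
The level sets $\{w=-nt\}$ are radial graphs. As $t\to-\infty$, their Weingarten maps are $I+4e^{2nt}A+O(e^{4nt})$, where
\[
A=e^{-2\varphi}\big(\tfrac12(1-|\nabla\varphi|^2)I+\nabla\varphi\otimes\nabla\varphi-\nabla^2\varphi\big),\qquad \tr A=\tfrac12e^{-2\varphi}\cR[\varphi].
\]
\end{lemma}

\begin{proof}
For a radial graph $r=\varrho(\xi)$, put $W=(1+|\nabla\varrho|^2/\sinh^2\varrho)^{1/2}$. Then
\[
g_{ij}=\sinh^2\varrho\,(g_0)_{ij}+\varrho_i\varrho_j,\qquad Wh_{ij}=(g_{ij}+\varrho_i\varrho_j)\coth\varrho-\varrho_{ij},
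\]
and the flow is $\partial_t\varrho=-WH$. Substitute $\varrho=-nt+\chi(\xi,s)$ with $s=e^{2nt}$. The equation becomes $\partial_s\chi=(n-WH)/(2ns)$. Both $\coth\varrho-1$ and $\sinh^{-2}\varrho$ are analytic functions of $e^{-2\varrho}=se^{-2\chi}$ which vanish at $0$. So this is a quasilinear equation whose coefficients are smooth up to $s=0$, where it reads
\[
\partial_s\chi=\tfrac1ne^{-2\chi}\big(2\Delta\chi-2|\nabla\chi|^2-n\big).
\]
It is strictly parabolic, and so it has a smooth solution on some $\Sn\times[0,s_0]$ with $\chi(\cdot,0)=\varphi$. Since $\partial_t\varrho=-n+O(s)$, the graphs foliate a neighborhood of infinity. Let $w=-nt$ on the graph at time $t$. Both expansions follow from Taylor's formula in $s$.
\end{proof}

\begin{proposition}\label{prop:trace}
Let $u\in\cA_c$ and $f=f_u$. Then $f\in\cC$, and for all $x,y\in\HH$,
\begin{equation}\label{eq:twosided}
E_f(x)\le u(x)\le\max\big\{E_f(y)+\log(2\cosh d(x,y)),\,c\big\}.
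\end{equation}
\end{proposition}

\begin{proof}
The lower bound follows by letting $r\to\infty$ in $u(x)\ge u(r,\zeta)-d(x,(r,\zeta))$.

Suppose that $w$ is a continuous supersolution on $\HH$, and that $r-w$ converges uniformly to a continuous function $\varphi\le f$. We claim that
\begin{equation}\label{eq:barrier}
u\le\max\{w,c\}.
\end{equation}
For $\eta>0$, the open sets $\{\xi:r-u(r,\xi)>\varphi(\xi)-\eta\}$ increase with $r$ and cover $\Sn$. Hence $u\le w+2\eta$ outside a compact set. Lemma \ref{lem:comp} gives $u\le\max\{w+2\eta,c\}$, and the claim follows.

If $f\equiv+\infty$, then \eqref{eq:barrier} applies to $\log(2\cosh r)-m$ for every $m$, and so $u\equiv c$. This is excluded. Therefore $E_f$ is finite. The upper bound in \eqref{eq:twosided} is \eqref{eq:barrier} for $w=E_f(y)+\log(2\cosh d(\cdot,y))$.

Now let a smooth $\varphi$ touch $f$ from below at $\xi_0$. After changing $\varphi$ away from $\xi_0$, we may assume $\varphi\le f$ on $\Sn$. Let $w$ be given by Lemma \ref{lem:smooth}. For large $a$, the function $\max\{w,a\}$, extended by $a$, is a supersolution on $\HH$. By \eqref{eq:barrier} and the lower bound in \eqref{eq:twosided},
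\[
w\ge u\ge\log P(\cdot,\xi_0)-\varphi(\xi_0)
\]
near infinity. We evaluate this at $x_r=(r,\exp_{\xi_0}(2e^{-2r}\nabla\varphi(\xi_0)))$. By \eqref{eq:P}, we have $\log P(x_r,\xi_0)=r-e^{-2r}|\nabla\varphi(\xi_0)|^2+O(e^{-4r})$. Together with \eqref{eq:wexp}, this gives
\[
0\le w(x_r)-\log P(x_r,\xi_0)+\varphi(\xi_0)=\frac{e^{-2r}}{n}\cR[\varphi](\xi_0)+O(e^{-4r}).
\]
Hence $\cR[\varphi](\xi_0)\ge0$, and $f\in\cC$.
\end{proof}

\subsection{Uniqueness of ancient solutions}

\begin{theorem}\label{thm:unique}
If $u,v\in\cA_c$ and $f_u\ge f_v$, then $u\le v$.
\end{theorem}

\begin{proof}
Put $f=f_v$, so that $E_{f_u}\le E_f$ and $v\ge\max\{E_f,c\}$. Taking $y=x$ in \eqref{eq:twosided}, we get
\[
\tau:=\sup(u-v)\le\log2 .
\]
Suppose that $\tau>0$.

We first show that $u-v$ is small on most of each large sphere. Fix $\ell>0$ with $e^{-2\ell}\le\tau/8$. Apply \eqref{eq:twosided} to $u$ with $x=(R,\xi)$ and $y=(R-\ell,\xi)$. By Lemma \ref{lem:pot}(iii),
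\[
(u-v)(R,\xi)\le f(\xi)-f_{\sigma(R-\ell)}(\xi)+e^{-2\ell}.
\]
By Lemma \ref{lem:pot}(ii) and Chebyshev's inequality, the set
\[
Z_R=\{\xi\in\Sn:(u-v)(R,\xi)>\tau/4\}
\]
has measure at most $C(n,\tau)Re^{-2R}$ for large $R$.

Next we construct a weight. Let $\beta=n-\frac32$ and
\[
\Theta_R(x)=\Lambda e^{3R/2}\int_{Z_R}P(x,\zeta)^\beta\,d\zeta,
\]
where $\Lambda=\Lambda(n,\tau)$ is chosen below. From \eqref{eq:busemann} we get $|DP^\beta|=\beta P^\beta$ and
\[
\tr_VD^2P^\beta\le\big(\beta(\beta+1)-n\beta\big)P^\beta=-\tfrac{\beta}{2}P^\beta
\]
for every hyperplane $V$. Hence $\Theta_R$ satisfies \eqref{eq:Theta}. By the bound for the measure of $Z_R$, we have $\Theta_R\to0$ locally uniformly as $R\to\infty$.

Call a point $x=(R,\xi)$ \emph{bad} if $(u-v)(x)>\tau/2$. Since $u-v$ is $2$-Lipschitz, $Z_R$ then contains the cap of radius $\tau e^{-R}/4$ about $\xi$. For $\zeta$ in this cap and $d(x,y)\le1$, we have $P(y,\zeta)\ge P(x,\zeta)/e\ge e^R/(2e)$. As $\frac32-n+\beta=0$, we can choose $\Lambda$, independently of $R$, so that $\Theta_R\ge1$ within distance $1$ of every bad point.

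Let $\varepsilon=\min\{\varepsilon_0,\tau/2\}$ and $\rho=\varepsilon(1-\Theta_R)_+^2$. By Lemma \ref{lem:super}(ii), $v_\rho$ is a supersolution, and clearly $v_\rho\ge c$. We claim that $u\le v_\rho+\tau$ on the sphere $\{r=R\}$. At a bad point this holds because $v_\rho=v$ there. At any other point,
\[
u\le v+\tau/2\le v_\rho+\varepsilon+\tau/2\le v_\rho+\tau .
\]
By Lemma \ref{lem:comp}, $u\le v_\rho+\tau$ on $\{r\le R\}$. As $R\to\infty$ we have $\rho\to\varepsilon$ locally uniformly. Using the continuity of $u$, we conclude that
\[
u(x)\le v(y)+\tau\qquad\text{whenever } d(x,y)\le\varepsilon .
\]

Finally, fix $y$ and compare $u$ on the ball of radius $\varepsilon$ about $y$ with the solution
\[
v(y)+\tau-\log\cosh\varepsilon+\log\cosh d(\cdot,y),
\]
which is at least $c$. We obtain $u(y)-v(y)\le\tau-\log\cosh\varepsilon$. Since $y$ is arbitrary, this contradicts the definition of $\tau$.
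\end{proof}

\subsection{Existence of ancient solutions}

\begin{theorem}\label{thm:exist}
For every $f\in\cC$ there is $u\in\cA$ with $f_u=f$. If $f$ is smooth and $\cR[f]>0$, then $u$ agrees near infinity with the solution of Lemma \ref{lem:smooth}. In general, $u$ is the decreasing limit as $\sigma\downarrow0$ of the solutions $u_\sigma$ with data $f_\sigma$.
\end{theorem}

\begin{proof}
First let $f$ be smooth with $\cR[f]>0$, and let $w$ be given by Lemma \ref{lem:smooth}. Fix $a$ so large that $w$ is defined and $|Dw|=n/H<1$ on and outside the level set $\{w=a-2\}$. Let $G$ be the region enclosed by $\{w=a+1\}$. Choose a smooth function $\theta$ on $(a-1,\infty)$ with $\theta'\ge1$, with $\theta(s)=s$ for $s\ge a$, and with $\theta(s)\to-\infty$ as $s\downarrow a-1$. Choose $C$ so that $\cosh r-C\le a-1$ on $G$, and set
\[
\underline u=\max\{\theta(w),\cosh r-C\},\qquad \overline u=\max\{w,a-1\}.
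\]
On and inside $\{w=a-1\}$, each maximum stands for its second entry. Since $\tr_VD^2\cosh r=n\cosh r$, the function $\underline u$ is a subsolution in $G$. The function $\overline u$ is a supersolution. Moreover $\underline u\le\overline u$, and both equal $w$ where $w\ge a$. Perron's method \cite{CGG,CIL} and Lemma \ref{lem:comp} give a continuous solution between them. Extending it by $w$, we obtain a solution $u$ on $\HH$ which is bounded below and equals $w$ on $\{u\ge a\}$.

We have to show that $u$ is $1$-Lipschitz. Write $u^c=\max\{u,c\}$. The function $u^a$ is $1$-Lipschitz, and the distance between $\{u=a\}$ and $\{u=a+1\}$ is $1+\delta$ for some $\delta>0$. Suppose that $u^c$ is $1$-Lipschitz for some $c\le a$. If $u(x)\ge a+1$ and $u(y)\le a$, then the geodesic from $y$ to $x$ meets both level sets, so
\[
u^c(x)-u^c(y)\le d(x,y)-\delta .
\]
Put $v=u^{c-\delta}$. Then $v\ge u^c-\delta$, and $v=u^c$ on $\{u\ge a\}$. Hence $v(x)\le v(y)+d(x,y)$ for all $y$ whenever $u(x)\ge a+1$. The function $\hat v$ of Lemma \ref{lem:super}(i) is therefore a supersolution which equals $u$ on $\{u\ge a+1\}$. Lemma \ref{lem:comp} gives $u\le\hat v$. Since also $c-\delta\le\hat v\le v$, we get $v=\hat v$, so $u^{c-\delta}$ is $1$-Lipschitz. After finitely many steps we conclude that $u\in\cA$.

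Now let $f\in\cC$ be arbitrary. By Lemma \ref{lem:pot}(i), the solutions $u_\sigma$ exist. They decrease as $\sigma\downarrow0$ by Theorem \ref{thm:unique}, and $u_\sigma\ge E_{f_\sigma}\ge E_f>-\infty$ by \eqref{eq:twosided}. Hence they converge locally uniformly to some $u\in\cA$. From $u\le u_\sigma$ we get $f_u\ge f_\sigma$ for all $\sigma$. From $u\ge E_f\ge r-f$ we get $f_u\le f$. Thus $f_u=f$.
\end{proof}

One more fact is needed to treat immersed solutions.

\begin{lemma}\label{lem:embed}
A compact ancient solution in $\HH$ with $H\ge n$ is properly embedded.
\end{lemma}

\begin{proof}
Fix a time $t_0$ and let $Q=M\times(-\infty,t_0]$. The map $F:Q\to\HH$ is a local diffeomorphism. The pulled back metric $H^2dt^2+g_t$ makes $Q$ a complete metric space, because $H\ge n$. Let $K$ be the complement of an open ball containing $M_{t_0}$. Lifts of paths in $K$ cannot reach $\partial Q$, so the local isometry $F^{-1}(K)\to K$ is a covering. The set $F^{-1}(K)$ is nonempty, since a compact solution in a fixed ball has bounded lifetime.

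As $n\ge2$, the set $K$ is simply connected. So a component $K'$ of $F^{-1}(K)$ is mapped homeomorphically onto $K$. It is closed and noncompact, and its boundary is compact. For very negative $t_1$, the connected set $M\times(-\infty,t_1]$ meets $K'$ and misses $\partial K'$, so it lies in $K'$. Thus $M_t$ is embedded for $t\le t_1$, and hence for all $t$. The vector $\vec H$ points into the enclosed region at a point farthest from $o$, and therefore everywhere.
\end{proof}

We can now combine these results.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The first assertion follows from Proposition \ref{prop:trace} and Theorems \ref{thm:unique} and \ref{thm:exist}.

For the second assertion we may assume, by Lemma \ref{lem:embed}, that $M_t=\partial\Omega_t$, $t<T$, is properly embedded. The boundaries move inward with positive speed, so the $\Omega_t$ are strictly nested. For $c>-nT$, define
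\[
v(x)=\max\big\{c,\,-n\sup\{t:x\in\Omega_t\}\big\}
\]
on the open set $O=\bigcup_t\Omega_t$. This function is locally $1$-Lipschitz, because $H\ge n$. Its sublevel sets are closed in $\HH$, so it would tend to $+\infty$ along any geodesic segment leaving $O$. Hence $O=\HH$ and $v\in\cA_c$.

The function $f_v\in\cC$ does not depend on $c$. Indeed, the functions $v$ for different $c$ agree near the end of any ray on which one of them tends to $+\infty$, and along the other rays the limit \eqref{eq:trace} is $+\infty$. Let $u\in\cA$ be the solution with $f_u=f_v$. For the same reason, $\max\{u,c\}\in\cA_c$ has the same data at infinity as $u$. Theorem \ref{thm:unique} gives $v=\max\{u,c\}$ for every $c>-nT$. Therefore $M_t=\{u=-nt\}$ for all $t<T$. These level sets determine $f_u$, and hence $u$.
\end{proof}

\section{Geometry of ancient solutions}

\subsection{Ancient solutions and Poisson integrals}

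\begin{proof}[Proof of Theorem \ref{thm:poisson}]
The chordal distance of the round metric $P(x,\cdot)^2g_0$ is given by $|\xi-\zeta|_x^2=P(x,\xi)P(x,\zeta)|\xi-\zeta|^2$. Put $f=f_u$ and $f^x=f-\log P(x,\cdot)$. For $n\ge3$ we obtain
\begin{equation}\label{eq:base}
e^{\gamma f^x(\xi)}=\int|\xi-\zeta|_x^{-2\gamma}\,P(x,\zeta)^\gamma\,d\mu(\zeta),
\end{equation}
and for $n=2$ we obtain $f^x(\xi)=-\Pi(x)-\int\log|\xi-\zeta|_x^2\,d\mu(\zeta)$. Since $|\xi-\zeta|_x\le2$, we have $f^x\ge-\Pi(x)-\log4$.

The mean of $|\cdot-\zeta|^{1-n}$ over $\Sn$ is $1$. By Jensen's inequality, the means of $|\cdot-\zeta|^{-2\gamma}$ and $-\log|\cdot-\zeta|$ are at most $1$ and $0$, respectively. Averaging in $\xi$ with respect to $P(x,\cdot)^2g_0$, we get $\inf f^x\le-\Pi(x)$. As $E_f(x)=-\inf f^x$, we have shown that $\Pi\le E_f\le\Pi+\log4$. By \eqref{eq:twosided}, $E_f\le u\le E_f+\log2$. This proves the estimate. In particular, all $\Omega_t$ are compact if and only if $\Pi\to+\infty$ at infinity.

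Let $n\ge3$, and put $m(\sigma)=\sup_\xi\sigma^{-\gamma}\mu(B(\xi,\sigma))$. For $r\ge1$ and $\sigma=\sigma(r)$, the kernel \eqref{eq:P} is comparable to $\sigma/(\sigma^2+|\xi-\zeta|^2)$. A dyadic decomposition gives
\[
C^{-1}m(\sigma)\le\sup_\xi e^{-\gamma\Pi(r,\xi)}\le C\sum_{j\ge0}2^{-j\gamma}m(2^j\sigma).
\]
If $m(\sigma)\to0$ as $\sigma\to0$, then $m$ is bounded and the series tends to zero. This proves (i).

Let $n=2$. Then $\Pi$ is convex by \eqref{eq:busemann}, and $\Pi(r,\xi)/r\to1-2\mu(\{\xi\})$ by dominated convergence. A convex function tends to $+\infty$ at infinity if and only if its asymptotic slope along every ray from $o$ is positive. This proves (ii).
\end{proof}

Here is an example with a singularity. Let $n\ge3$, and let $\mu$ be the sum of two antipodal unit masses, so that the metric at infinity is a Schwarzschild metric. By Theorem \ref{thm:poisson}, $u$ tends to $-\infty$ at both ends of the axis and is bounded below on the hyperplane through $o$ orthogonal to it. For small $\sigma$, the compact flow given by $u_\sigma$ is therefore a smooth sphere at very negative times and is disconnected at some later time.

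\begin{proof}[Proof of Theorem \ref{thm:klein}]
Solutions on the quotient are the $\Gamma$-invariant elements of $\cA$. By Theorem \ref{thm:main}, they correspond to the $\Gamma$-invariant metrics $e^{2f}g_0$ with $f\in\cC$. By \eqref{eq:base}, the measure of such a metric with respect to the origin $x$ is $\mu_x=P(x,\cdot)^\gamma\mu$. So the metric is invariant if and only if $g_*\mu_x=\mu_{gx}$ for all $g\in\Gamma$. This says that $\mu$ is a $\Gamma$-invariant conformal density of dimension $\gamma$.

The theorem now follows from three results of Sullivan \cite{S1,S2} for nonelementary groups. Every invariant conformal density has dimension at least $\delta(\Gamma)$. If $\Gamma$ is not cocompact, in particular if $\delta(\Gamma)<n$, then such densities exist on $\Sn$ in every dimension at least $\delta(\Gamma)$. If $\Gamma$ is convex cocompact, then the density of dimension $\delta(\Gamma)$ is unique up to a constant factor, and this factor corresponds to a translation in time.
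\end{proof}

\subsection{Pinching of compact ancient solutions}

We prove Theorem \ref{thm:pinch} by an estimate which improves with time, in the spirit of the Hamilton--Ivey estimate for the Ricci flow.

\begin{proof}[Proof of Theorem \ref{thm:pinch}]
In this proof $\nabla$ and $\Delta$ refer to $M_t$. The evolution equations in $\HH$ (see \cite{H86,LXZ}) are
\[
(\partial_t-\Delta)H=(|h|^2-n)H,\qquad
(\partial_t-\Delta)|\ho|^2=-2|\nabla\ho|^2+2(|h|^2+n)|\ho|^2 .
\]
Fix $t_0$. For $t\ge t_0$, put
\[
\kappa(t)=n\big(1-e^{-2n(t-t_0)}\big),\qquad Z=\sqrt{n^2+\kappa|\ho|^2}.
\]
Then $\kappa'=2n(n-\kappa)$ and $|\nabla Z|^2\le\kappa|\nabla\ho|^2$. Hence
\[
2Z(\partial_t-\Delta)Z\le2\kappa|h|^2|\ho|^2+2n^2|\ho|^2=2|h|^2Z^2-2nH^2 .
\]
It follows that
\[
(\partial_t-\Delta)(Z-H)\le\Big(|h|^2+\frac{nH}{Z}\Big)(Z-H).
\]
At time $t_0$ we have $Z=n\le H$, so the maximum principle gives $Z\le H$ for $t\ge t_0$. Letting $t_0\to-\infty$, we obtain \eqref{eq:pinch}.

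By the Gauss equation, the scalar curvature of $M_t$ is $\frac{n-1}{n}(H^2-n^2)-|\ho|^2$. This is nonnegative if \eqref{eq:pinch} holds, and its nonnegativity implies $H\ge n$.
\end{proof}

To see that the exponent in \eqref{eq:LXZ} is optimal, take a smooth $f$ which is small in $C^2$ and for which $e^{2f}g_0$ is not round. The corresponding solution is not a family of spheres. By Lemma \ref{lem:smooth}, it has $H>n$ for very negative $t$, and $|\ho|/(H-n)\to|\mathring A|/\tr A$ uniformly as $t\to-\infty$. This limit is as small as we wish. Since $(H-n)^2\le H^2(1-n^2/H^2)^2$, for any given $k>0$ we obtain a compact solution which satisfies \eqref{eq:LXZ} with $\varepsilon=0$ on some interval $(-\infty,t_0)$.

\subsection{Ancient solutions in dimension two}

We use the theorem of Andrews--Chen \cite{AC} that a closed surface in $\mathbb{H}^3$ with positive intrinsic curvature keeps this property under mean curvature flow and contracts smoothly to a round point. In terms of the principal curvatures, the condition is $\lambda_1\lambda_2>1$.

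\begin{proof}[Proof of Theorem \ref{thm:surface}]
Let $u_\sigma\downarrow u$ be the approximations in Theorem \ref{thm:exist}. By Lemma \ref{lem:smooth}, their level surfaces near infinity satisfy
\[
\lambda_1\lambda_2=1+4e^{4t}\tr A+O(e^{8t})>1 .
\]
By \cite{AC}, these surfaces continue as a smooth convex solution with $\lambda_1\lambda_2>1$, and hence $H>2$, until they shrink to a point. By Theorem \ref{thm:main}, this solution consists of the level sets of $u_\sigma$. So the sublevel sets of $u_\sigma$ are convex, and the same is true for $u$.

A subsolution is not constant on any open set. For $a>\inf u$, it follows that $\{u=a\}$ is the boundary of the open convex set $\{u<a\}$. Fix $x_0\in\{u=a\}$ and a closed ball $B\subset\{u<a\}$. We work in the Klein model, in a thin cylinder around a short segment through $x_0$ which points away from the center of $B$. Then $u<a$ on one end of the cylinder and $u>a$ on the other. For small $\sigma$ and $|a'-a|$, the surfaces $\{u_\sigma=a'\}$ are therefore graphs over the cross-section. They are uniformly Lipschitz, because they bound convex sets containing $B$. The graph functions solve a quasilinear parabolic equation with smooth coefficients, so the interior estimates \cite{L} bound all their derivatives uniformly in $\sigma$. Hence the level sets of $u$ form a smooth solution near $x_0$, with $\lambda_1\lambda_2\ge1$.

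By Theorems \ref{thm:main} and \ref{thm:poisson}, the congruence classes of maximal compact solutions with $H\ge2$ now correspond to the metrics $e^{2f}g_0$, $f\in\cC$, whose curvature measure $4\pi\mu$ has all atoms less than $2\pi$. Here two metrics are identified if they differ by a M\"obius transformation, which may reverse orientation. By the theorems of Reshetnyak and Huber \cite{R,Hu}, these classes are exactly the isometry classes of metrics on $\mathbb{S}^2$ with nonnegative curvature in the sense of Alexandrov. By the theorems of Alexandrov and Pogorelov \cite{Al,Po}, each such metric is realized by a closed convex surface in $\mathbb{R}^3$, possibly a doubly covered planar convex domain, and this surface is unique up to congruence.
\end{proof}

\end{document}
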